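# Topologically equivalent plane holomorphic foliations are equisingular

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topologically equivalent germs of singular holomorphic foliations of $(\mathbb C^2,0)$ have isomorphic reductions of singularities. No hypothesis is made on the foliations or on the regularity of the homeomorphism. In particular the algebraic multiplicity, which is the multiplicity of the generic polar curve, is a topological invariant. This answers a question of Mattei. The equisingularity type of the formal separatrices, divergent ones included, is also a topological invariant.

## 1. Introduction

Let $\mathcal F$ be a germ of foliation of $(\mathbb C^2,0)$, defined by a holomorphic form $\omega=A\,dx+B\,dy$ with an isolated zero. Its *algebraic multiplicity* $\nu(\mathcal F)=\min(\operatorname{ord}A,\operatorname{ord}B)$ is the multiplicity of the generic polar curve $aA+bB=0$. A *topological equivalence* is a germ of homeomorphism of $(\mathbb C^2,0)$ taking leaves to leaves.

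Corral [Co] studied how far the topology of the separatrices determines the generic polar curve. Her setting is that of *generalized curves*, the foliations with no saddle-node in their reduction. For these, the convergent separatrices determine the reduction and the multiplicity. In general they determine neither, and two basic questions have remained open.

* Is $\nu(\mathcal F)$ a topological invariant? This is Mattei's question; see [R1] and [CRS, Conjecture 1].
* Do topologically equivalent foliations have isomorphic reductions, as curves do by Zariski's theorem? See the introduction of [MR].

**Previous results.** Camacho, Lins Neto and Sad [CLS] answered both questions for generalized curves. A foliation is of *second type* if no saddle-node of its reduction has its weak separatrix in the exceptional divisor. The invariance of $\nu$ is known for second type foliations whose separatrices all converge (Mattei–Salem [MS], Genzmer–Mol [GM]), and under related hypotheses (Câmara–Reis–Sampaio [CRS]). Rosas proved that $\nu$ is a bilipschitz invariant [R1] and that topological equivalences preserve nodal separators [R2]. Mol and Rosas [MR] proved that $C^\infty$ equivalences preserve the equisingularity type of the formal separatrices, and also the reduction in the second type case.

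We answer both questions for all foliations.

**Terminology.** A singular point is *simple* if a defining vector field has eigenvalues $1$ and $\lambda\notin\mathbb Q_{>0}$. It is a *node* if $\lambda>0$ and a *saddle-node* if $\lambda=0$. We call it a *saddle* in all other cases, including $\lambda\notin\mathbb R$. A saddle-node has a convergent *strong* branch and a possibly divergent *weak* branch. Its *rank* $k$ is its Milnor number minus one.

The *minimal reduction* $\pi:(M,D)\to(\mathbb C^2,0)$ is the minimal composition of point blow-ups with the following properties. All singular points are simple. The non-invariant (*dicritical*) components of $D$ are pairwise disjoint, contain no singular point, and are transverse to the foliation. If $\mathcal F$ is already simple, we put $D=\emptyset$.

**Theorem 1.** *Let $h$ be a topological equivalence between germs of singular holomorphic foliations $\mathcal F$ and $\mathcal F'$ of $(\mathbb C^2,0)$. There are bijections between the components of $D$ and $D'$, and between the formal separatrices of $\mathcal F$ and $\mathcal F'$, with the following properties.*

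1. *They preserve incidence in the reductions, self-intersection numbers of exceptional components, and dicriticity.*
2. *A convergent separatrix $S$ corresponds to $h(S)$, and divergent separatrices correspond to divergent ones.*
3. *Saddles correspond to saddles, and nodes to nodes with the same eigenvalue ratio. Saddle-nodes correspond to saddle-nodes of the same rank, with weak branches corresponding.*

**Corollary 2.** *Under the same hypothesis:*

* (a) $\nu(\mathcal F)=\nu(\mathcal F')$.
* (b) *Corresponding finite unions of formal separatrices are equisingular.*
* (c) *$\mathcal F$ is of second type if and only if $\mathcal F'$ is.*
* (d) *The generic polar curves have the same intersection numbers with corresponding formal separatrices.*

The full equisingularity type of the generic polar is not a topological invariant, even for Hamiltonian foliations [Co, Remark 1].

**Method.** The equivalence preserves convergent separatrices. It therefore preserves the groupoid of leafwise paths that enter and leave the singularity along them. We show that this groupoid recognizes the first branching component of $D$ met from a separatrix, and that it splits there as a free product. The cyclic order on the boundaries of the leaves identifies the factors. We remove that component and repeat.

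Decomposition into blocks and leafwise homotopy are central to the work of Marín and Mattei [MM]. Their incompressibility theorem can fail when there are saddle-nodes [Te], and we do not use it. Standard facts on simple singularities and index formulas are in [B].

## 2. Walls, regions and arcs

### 2.1. The decomposition

Fix a finite set $\mathcal S$ of convergent separatrices. We require it to contain every convergent separatrix through a singular point of the reduced foliation, and at least one separatrix through each dicritical component. Let $Z\subset M$ be the union of $D$ and these curves. Its dual graph is a tree. Let $f_S$ be a reduced equation of $S$ in $\mathbb C^2$, and put $f=\prod_{S\in\mathcal S}f_S$.

The *special points* of an invariant component $C$ of $Z$ are its singular points and its *crossings* with dicritical components. A saddle-node is a *strong* or *weak* point of $C$ according to which of its branches $C$ is. Every special point is a corner of $Z$, except for saddle-nodes with divergent weak branch.

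Around each special point choose a small closed bidisc $\{|x|\le\delta,\ |y|\le\delta'\}$, its *box*, in which the branches of $Z$ are axes. For a component $E$ of $D$, let $E^\circ$ be the complement in $E$ of the interiors of the boxes. Choose a tubular neighbourhood of $E^\circ$, the *block* of $E$, whose fibres over $\partial E^\circ$ are coordinate discs of the boxes. Let $W_0$ be the part of the union of boxes and blocks where $0<|f|<\eta$, with $\eta$ small. We also regard $W_0$ as a subset of $\mathbb C^2$.

If $C=\{y=0\}$ is an invariant component of $Z$ in the box of $p$, its *wall* at $p$ is
$$H=H_{C,p}=\{|x|=\delta\}\cap W_0 .$$
The leaves cut $H$ in curves, called *lines*, which we orient by $\arg x$. A line is *complete* if it can be followed indefinitely in both directions; closed lines are allowed. The punctured disc $\Sigma_H=\{x=\delta\}\cap H$ is the *transversal* of $H$. For $z\in\Sigma_H$, let $\gamma_H(z)$ be the segment of line that starts at $z$ and makes one turn.

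A *region* is a piece obtained by cutting $W_0$ along walls, which lies on the box side of each of its boundary walls. For example, $W_0$ is a region with one boundary wall for each $S\in\mathcal S$. The leaves of a region are oriented surfaces with boundary.

**Convention on germs.** The *size* of a point is $|f|$, and the size of a set or path is the supremum of $|f|$ on it. All statements concern objects of sufficiently small size. A construction is *small* if the size of its output tends to zero, uniformly, with the size of its input. For instance, lifting a fixed path or homotopy from a leaf contained in $Z$ to nearby leaves is small. A *collar* of $H$ is a foliated product $H\times[0,1]$ for which both $z\mapsto\{z\}\times[0,1]$ and the projection to $H$ are small.

### 2.2. Arcs

An *arc* of a region $W$ is a path in a leaf of $W$, up to homotopy in that leaf with fixed endpoints. Its size is the infimum of the sizes of its representatives. Arcs are composed from left to right, and $z\alpha$ denotes the endpoint of an arc $\alpha$ starting at $z$. The arcs near $\alpha$ are its lifts to nearby leaves. Thus an arc between transversals is locally determined by its source.

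Three distinct boundary points of the universal cover $\widetilde L$ of a leaf have a *cyclic order*: that of the legs of an embedded tripod joining them.

**Lemma 3.**

* (a) *Homotopic paths of size $<\epsilon$ are homotopic through paths of size $<\epsilon$.*
* (b) *A limit of trivial arcs is trivial. Hence, for two continuously varying arcs between transversals with the same source, equality is an open and closed condition.*

*Proof.* (a) A Jordan curve in $\widetilde L$ bounds a disc. By the maximum principle, the components of $\{|f|<\epsilon\}$ in $\widetilde L$ are therefore simply connected.

(b) This is the absence of vanishing cycles, as in [I]. Let $X$ be a vector field defining $\mathcal F$, with complex time $t$. Let trivial arcs $\alpha_n$ tend to a loop $\alpha$, which we push into the interior of $W$. All these loops have zero $dt$-period. So we can represent $\alpha$, and $\alpha_n$ for large $n$, by solutions of $du=X(u)\,dt$ along a single closed edge path of a fine square grid in $\mathbb C$.

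Lift $\alpha_n$ to the universal cover of its leaf and fill in the holes. We obtain a simply connected compact complex $K_n$ made of lifted edges and squares. By Stokes' formula the number of squares is bounded. Along a subsequence, the $K_n$ are therefore one complex $K$, with the same marked loop and the same map $t$.

The solutions $u_n:K\to\mathbb C^2$ converge on the loop, hence on $K$ by the maximum principle. The limit is a solution. It takes values in $W$, because $|f\circ u_n|$ lies between its extreme values on the loop. It contracts $\alpha$. ∎

A *family* is a germ of continuous map from a punctured disc to the space of arcs, such that the size tends to zero at the puncture and the source map is transversally a local homeomorphism. If the sources lie in a wall $H$, a loop around the puncture defines the *class* of the family in $\pi_1(H)\cong\mathbb Z^2$. If they lie in $\Sigma_H$, the source map is a finite covering near the puncture.

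A family is *tangential* if its arcs are represented by segments of lines whose size tends to zero.

### 2.3. The boxes

**Lemma 4.**

* (a) *The box of a saddle is a collar between its two walls.*
* (b) *At a node or a crossing, the line through a small point of a wall is complete and small, and its leaf in the box is $(\text{line})\times[0,1)$. The holonomy is an irrational rotation at a node and the identity at a crossing.*
* (c) *The strong wall of a saddle-node of rank $k$ contains $2k$ transverse punctured discs, $k$ "positive" and $k$ "negative". The lines through them are complete and small, and their size tends to zero at both ends. Every small complete line meets the union of these discs exactly once. A line through a negative disc bounds a half-plane, which is its whole leaf in the box.*
* (d) *Suppose that the weak branch converges, and let $K$ be its wall. Each positive disc is joined homeomorphically to $\Sigma_K$ by a family of arcs. Small paths and homotopies in the box that start on $K$ can be pushed into $K$ by a small leafwise retraction.*

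*Proof.* (a) Write the field as $x\partial_x+\lambda y(1+o(1))\partial_y$, and choose $c$ with $\operatorname{Re}c<0<\operatorname{Re}c\lambda$. Along the real flow of $c$ times the field, $\log|x|$ decreases and $\log|y|$ increases, at comparable rates. The orbits of this flow give the collar.

(b) Use the local forms $x\partial_x+\lambda y\partial_y$ and $\partial_x$.

(c) Use Dulac's form $x^{k+1}\partial_x+(y+xg(x,y))\partial_y$. The function $w=-1/(kx^k)$ is a complex time, and $|w|\ge R$ in the box for some $R$. For small $\delta$ we have, on the strong wall $|y|=\delta'$,
$$\left|\frac{d\log y}{dw}-1\right|<\frac1{10}.\tag{1}$$
So the lines are nearly vertical in the $w$-plane. Take the $2k$ discs on which $w$ is real, and give each the sign of $w$. The assertions about complete lines follow.

By (1), decreasing $\operatorname{Re}w$ points into the box along the strong wall. Starting from a line through a negative disc, this flow never leaves the box and sweeps out the half-plane to the left of the line.

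(d) We may take the weak branch to be $y=0$. Then $y$ divides $g$, and (1) holds throughout the box. The lifts of a ray $w\in[R,\infty)$ join a fibre of $K$ to a positive disc.

Between two consecutive positive rays, $w$ ranges over $\{|w|\ge R,\ 0\le\arg w\le2\pi\}$. Take a small segment of a line of $K$ over the circle $|w|=R$. Prolong its two ends along the rays until they reach the strong wall. Continue along the lines of that wall, upwards from the first end and downwards from the second.

These curves bound a closed simply connected domain $\Omega$ containing the negative real direction. Every point of $\Omega$ is reached from $\partial\Omega$ by moving horizontally to the left, which decreases $|y|$. So the solution $y(w)$ extends over $\Omega$, and its graph is a whole leaf of this sector of the box.

The graph is small: on a bounded part of $\Omega$, $y$ tends to zero with the initial segment, and elsewhere $x$ is small. A small path starting on $K$ crosses the positive rays only at small points, so it stays in a union of such graphs. Retract each graph onto its initial segment, collapsing the two rays. ∎

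### 2.4. The chain of a wall

Let $H=H_{C_0,p_0}$ be a boundary wall of a region $W$. We follow the divisor into $W$. Given $C_j$ and $p_j$, let $C_{j+1}$ be the other branch at $p_j$.

* If $p_j$ is a node, a crossing, a strong point or a weak point of $C_j$, stop. We call $H$ *nodal*, *dicritical*, *strong* or *weak*, respectively.
* If $p_j$ is a saddle and $H_{C_{j+1},p_j}\subset\partial W$, stop. We call $H$ a *product* wall.
* Otherwise the block of $C_{j+1}$ lies in $W$. If $C_{j+1}$ has one special point, stop and call $H$ *dead*. If it has at least three, stop and call $H$ *branched*. If it has two, continue with its other special point $p_{j+1}$.

This gives seven *types* of wall, and a *chain* $C_0,p_0,\dots,C_r,p_r,C_{r+1}$. We call $C_{r+1}$ the *end* of $H$. The part of $W$ from $H$ up to the last box is a collar. If $p_r$ is a saddle, the collar includes that box.

Assume that $H$ is not weak. By minimality, $C_j^2\le-2$ for $1\le j\le r$, and also for $j=r+1$ if $H$ is dead. Indeed, contracting a $(-1)$-curve among these would produce a simple or regular point and give a smaller reduction.

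Let $\mu_j\in\pi_1(H)$ be the meridian of $C_j$. If $H$ is strong, $\mu_{r+1}$ is the class of the discs of Lemma 4(c); this defines it when the end is divergent. Consecutive meridians form a basis, and
$$\mu_{j-1}+\mu_{j+1}=-C_j^2\,\mu_j .\tag{2}$$
So the *degrees* of the $\mu_j$, meaning the winding numbers of $x$ on $H$, form a strictly increasing sequence $0,1,\dots$.

If $H$ is dead, the leaves of $W$ are discs. Their boundary class $\mu_{r+2}$ is given by (2). Its degree $n\ge2$ is the *order* of $H$, and it is the absolute determinant of the intersection matrix of $C_1,\dots,C_{r+1}$. Since the intersection matrix of $D$ is unimodular, expansion of its determinant at a vertex gives:
$$\text{two dead walls on the same component have coprime orders.}\tag{3}$$

The *terminal ray* of $H$ in $\pi_1(H)\otimes\mathbb R$ is spanned by

* $\mu_{r+2}$, if $H$ is dead;
* $\mu_{r+1}+\lambda\mu_r$, the asymptotic direction of the lines, if $H$ is nodal;
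* $\mu_{r+1}$, in the other non-weak cases.

It always has positive degree.

The next lemma is a form of the separatrix theorem [CS]; compare [To, ORV].

**Lemma 5.** *From each invariant component of $Z$ there is a path in the dual tree to a member of $\mathcal S$ which leaves each component through a saddle or through a weak point of that component.*

*Proof.* Suppose not. Among the components reachable by such steps there is then a subtree $T\subset D$, connected by saddles, from which no such step leads out. The other special points on $T$ are nodes, strong points and crossings. Their Camacho–Sad indices are real and nonnegative. Let $b_C\ge0$ be their sum on $C$.

The two indices at a saddle are reciprocal. So there are nonzero numbers $v_C$, $C\in T$, such that the index along $C$ at $C\cap\bar C$ is $-v_{\bar C}/v_C$. The index theorem gives
$$(C^2-b_C)v_C+\sum_{\bar C\in T,\ \bar C\text{ adjacent to }C}v_{\bar C}=0 .$$
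The matrix of this system is real symmetric and negative definite, a contradiction. ∎

## 3. Words and rigidity

Call a boundary wall $H$ of $W$ *peelable* in either of two cases:

* $H$ is branched;
* $H$ is strong, and its end has at least two special points and has its block in $W$.

Let $E$ be the end of a peelable wall $H$. Put $H_E=H_{E,p_r}$ and $\Sigma=\Sigma_{H_E}$. Let $H_1,\dots,H_s$ be the other walls of $E$, and $W_i$ the regions beyond them. Let $W^\circ$ be the union of the $W_i$ and the block of $E$. *Peeling* replaces $W$ by $W_1\sqcup\dots\sqcup W_s$. The boundary walls of $W$ other than $H$ are called *old*.

By Lemmas 3 and 4, small arcs of $W$ with endpoints in $W^\circ$ are the same as small arcs of $W^\circ$. The collar, together with a positive ray in the strong case, identifies $\Sigma$ with a disc in $H$ of class $\mu_{r+1}$. This identification respects cyclic orders.

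Choose disjoint paths $\sigma_i$ in $E^\circ$ with endpoints on the circle under $H_E$. We require that $\sigma_i$ cut off an annulus around the circle under $H_i$, and that the base point of $\Sigma$ lie in the remaining *central disc*. Identify $\Sigma_{H_i}$ with $\Sigma$ by holonomy across $\sigma_i$, and write $\gamma_i=\gamma_{H_i}$. With a suitable numbering,
$$\gamma=\gamma_1\cdots\gamma_s$$
is one turn along $H_E$, in the direction of the boundary orientation of the leaves of $W^\circ$.

A *letter of colour $i$* is a nontrivial arc of $W_i$ whose endpoints lie on $\Sigma_{H_i}$ or on old walls. A word is *reduced* if consecutive letters have different colours.

**Lemma 6.** *Every small arc of $W^\circ$ with endpoints on $\Sigma$ or on old walls is the product of a unique reduced word in small letters. The sequence of colours is locally constant, and the letters vary continuously.*

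*Proof.* Call a lift of $\sigma_i$ to $\widetilde L$ a *gate* of colour $i$. A gate that meets a small path is small and compact, and has both ends on $\partial\widetilde L$. So it separates $\widetilde L$. Distinct gates are disjoint.

If a path crosses a gate twice, replace the part between the crossings by a segment of the gate and push it off. Only gates meeting the original path are used, so the result is small. It crosses exactly the gates that separate its endpoints, each once.

A lift of the central disc contains one point over $\Sigma$ and has one gate of each colour. The part of $W^\circ$ beyond $\sigma_i$ retracts onto $W_i$. The path therefore spells a reduced word.

A small arc of $W_i$ that is trivial in $W^\circ$ is trivial in $W_i$. To see this, take a small null-homotopy by Lemma 3(a), and retract onto the gates whatever lies beyond them. It follows that a reduced word never crosses the same gate twice in succession. Since gates separate, the arc determines the sequence of gates, and then the letters.

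Finally, the letters lift to nearby leaves, and they remain nontrivial by Lemma 3(b). ∎

**Lemma 7.** *Let $H$ be any boundary wall of a region. A small segment $\gamma_H^n(z)$ with $n\ne0$ is a trivial arc only if $H$ is dead and its order divides $n$.*

*Proof.* Use induction on the number of blocks. If $H$ is branched, the $\gamma_i$ are letters by induction and $s\ge2$. So nonzero powers of $\gamma$ are nonempty reduced words, and no small closed line is null-homotopic.

In general, a leaf with a null-homotopic boundary circle is a compact disc. By Lemma 4 this does not happen for product, nodal, dicritical, strong or weak walls. ∎

In particular, a tangential family from $\Sigma_H$ to $\Sigma_H$ is a fixed power of $\gamma_H$, since the exponent is locally constant (modulo the order, if $H$ is dead).

**Lemma 8.** *Let $H$ be branched. For a non-tangential family from $H$ to $\partial W$, the sources can be slid continuously, along small segments of lines, to a covering of $\Sigma$. In particular the class of the family is a nonzero multiple of $\mu_{r+1}$.*

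*Proof.* Identify $H$ with $H_E$ through the collar, and pull the family back to the universal cover of the punctured disc. A continuous lift of the angle along the base circle numbers, by integers, the successive points at which the source line meets $\Sigma$. If the targets lie on $H$, do the same for the target line. If they lie on an old wall, omit all operations at the target below.

Fix a parameter and slide both endpoints to nearest numbered points. Delete initial and final subwords $\gamma^{\pm1}$ from the resulting reduced word for as long as possible. This slides the endpoints along small segments and leaves a reduced word $w$. By Lemmas 3(b) and 6, the same deletions apply at nearby parameters.

The word $w$ is empty exactly when the arc is a small segment of a line. This condition is thus open and closed, so by hypothesis $w$ is never empty.

Consider all further slides $\gamma^nw\gamma^m$ along segments below a fixed size at which Lemma 6 applies. We claim that their reduced lengths satisfy
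$$|\gamma^nw\gamma^m|\ge|w|+s(|n|+|m|)-c,\tag{4}$$
where $c$ depends only on $s$.

Since $w$ neither begins nor ends with $\gamma^{\pm1}$, at most $s$ of its letters are affected at each end. If $w$ is entirely absorbed, letters of $\gamma^n$ may then cancel against letters of $\gamma^m$. There are two cases.

* If $nm<0$, one such cancellation makes $w$ a power of $\gamma$, which is excluded.
* If $nm>0$, two successive cancellations force $s=2$ and make both $\gamma_1^2$ and $\gamma_2^2$ trivial. This contradicts Lemma 7 and (3).

This proves (4).

By (4), the slides of minimal reduced length have bounded $n$ and $m$. So they are small, and the numbers of their endpoints form a finite set which is locally constant in the parameter. Among their source points, choose the one with the least number. This point varies continuously, and it does not depend on the lifts of the angles. It therefore descends to the punctured disc and gives the required slide. ∎

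**Proposition 9.** *Let $H$ and $K$ be boundary walls of a region.*

* (a) *If $H$ is branched or strong and $K\neq H$, no family joins $\Sigma_H$ to $K$.*
* (b) *If $H$ is weak, every family from $H$ to $H$ is tangential, and no family joins $H$ to $\Sigma_K$ for $K\ne H$.*
* (c) *For every type of $H$, a family from $\Sigma_H$ to $\Sigma_K$ has $K=H$ and is a power of $\gamma_H$.*

*Proof.* (a) For branched $H$, apply Lemma 8, noting that $\mu_0$ and $\mu_{r+1}$ are independent. For strong $H$, Lemma 4(c) gives arbitrarily small points of $\Sigma_H$ whose leaves meet no other boundary wall.

(b) Use induction on the number of blocks. Let $p$ be the saddle-node ending the chain of $H$. The path of Lemma 5 from the strong branch of $p$ leaves $W$ through a wall $H_*\ne H$. Reading this path backwards shows that $H_*$ is branched or strong. By (a), no family joins $H$ to $\Sigma_{H_*}$.

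If the chain of $H_*$ ends at $p$, then $W$ consists of the box of $p$ and two collars, and Lemma 4(d) finishes the proof.

Otherwise $H_*$ is peelable, and $H$ is a weak wall of one of the resulting regions $W_i$. Consider a family from $H$ to $H$, or to $\Sigma_K$ with $K\ne H_*$. If it had more than one letter, its first letter would be a family of $W_i$ from $H$ to $\Sigma_{H_i}$. This is impossible by induction. So the family lies in $W_i$, where induction applies again.

(c) For branched walls use Lemma 8, and for weak walls use (b). For nodal, dicritical and dead walls, the claim follows from the description of the leaves. For a product wall, a family joining the two transversals would make $\mu_0$ and $\mu_{r+1}$ proportional, and the families from $H$ to $H$ are tangential.

Let $H$ be strong. Take a path tending to the puncture in a negative disc. Slide it along its complete lines into $\Sigma_H$, and lift it to the parameter disc of the family. Along this path the leaves are half-planes, so the arcs of the family are powers $\gamma_H^n$. The exponent is locally constant, hence constant. By Lemma 3(b), the family equals $\gamma_H^n$ near the puncture. ∎

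## 4. Matchings

Now let $h$ be as in Theorem 1. After replacing $\mathcal F'$ by its complex conjugate if necessary, we may assume that $h$ preserves the orientation of the leaves. Let $\chi=\pm1$ be its effect on the transverse orientation.

The image of a convergent separatrix is a convergent separatrix [CLS, Proposition 2]. So we can choose $\mathcal S$ such that both $\mathcal S$ and $\mathcal S'=h(\mathcal S)$ are as in §2.1. Primes refer to $\mathcal F'$.

Let $W$ and $W'$ be finite disjoint unions of regions. A *matching* between them consists of

* a bijection $H\mapsto H'$ between boundary walls,
* germs of homeomorphisms $\phi:\Sigma_H\to\Sigma_{H'}$,
* a germ of bijection $\Theta$, covering $\phi$, between the arcs with endpoints on these transversals,

subject to three conditions.

* **(M1)** $\Theta$ and $\Theta^{-1}$ are continuous and small, they respect composition, and $\Theta\gamma_H=\gamma_{H'}$.
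* **(M2)** For three distinct arcs with the same source, $\Theta$ preserves the cyclic order of their endpoints in $\widetilde L$.
* **(M3)** There are leafwise paths $\tau_z$ from $h(z)$ to $\phi(z)$, continuous in $z$, such that $\Theta\alpha$ is homotopic to $\tau_z^{-1}h(\alpha)\tau_{z\alpha}$ in the complement of $\mathcal S'$.

By suspension, $\phi$ extends to a homeomorphism $H\to H'$ preserving oriented lines, and $\Theta$ extends to all arcs with endpoints on $\partial W$. Property (M2) persists, because points can be moved along lines to the preceding points of the transversal, with ties ordered by angle.

The induced map $\phi_*:\pi_1(H)\to\pi_1(H')$ preserves degree and takes $\mu_0$ to $\chi\mu_0'$. Let $\ell_S$ be the winding number of $f_S$, so that $\ell_S(\mu_C)=\operatorname{ord}_Cf_S$ for the meridian $\mu_C$ of a component $C$. Meridians of the separatrices generate the first homology of the local complement of $\mathcal S$. So (M3) gives
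$$\ell_{h(S)}\circ\phi_*=\chi\,\ell_S\qquad(S\in\mathcal S).\tag{5}$$

**Proposition 10.** *For suitable boxes, $W_0$ and $W_0'$ are matched.*

*Proof.* Let $S_0$ be the closed disc cut out on $S\in\mathcal S$ by its box. Changing its radius changes $W_0$ by a collar. Choose the discs so that $h(S_0)$ lies in the interior of $S_0'$. We can also arrange, as germs,
$$W'_-\subset h(W_0)\subset W_0'\subset h(W_+),$$
where $W_+$ is $W_0$ with collars added and $W'_-$ is $W_0'$ with collars removed.

Retraction onto $W'_-$ shows that a small arc of $W_0'$ with endpoints on the discs $h(\Sigma_H)$ comes from a small arc of $h(W_0)$. Retraction of $W_+$ onto $W_0$ shows that this arc is unique.

In $S_0'$ choose an embedded path $\kappa$ from the image of the base point of $\partial S_0$ to the base point of $\partial S_0'$. Let it begin with the image of an outward radial segment, and let it meet $h(S_0)$ only at its origin. Lift $\kappa$ to nearby leaves, beginning with the images of radial segments. We obtain paths $\tau_z$ from $h(z)$, $z\in\Sigma_H$, to points $\phi(z)\in\Sigma_{H'}$. They lie in distinct plaques of a flow box along $\kappa$, and they meet $h(W_0)$ only at their origins.

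Define $\Theta$ by the formula in (M3). It is a small bijection with small inverse, by the preceding paragraphs. The loop $\kappa^{-1}h(\partial S_0)\kappa$ is homotopic to $\partial S_0'$ in the punctured disc. Lifting this homotopy gives $\Theta\gamma_H=\gamma_{H'}$.

Finally, $h$ takes a small embedded tripod in $\widetilde L$ to an embedded tripod with the same orientation. The disjoint paths $\tau_z$ prolong its legs to the boundary. This proves (M2). ∎

**Proposition 11.** *Matched walls have the same type. If they are not weak, $\phi_*$ preserves the terminal ray. Matched strong walls end at saddle-nodes of the same rank.*

*Proof.* Consider the following property of $H$, which a matching preserves:

> There is an $\epsilon>0$, and there are complete lines of arbitrarily small size, such that every arc of size $<\epsilon$ from one of these lines to $\partial W$ is a segment of that line.

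It holds for strong, nodal, dicritical and dead walls, by Lemma 4 and §2.4. It fails for branched walls, because of the arcs $\gamma_1$. It also fails for product and weak walls, because every small point is then joined to another boundary wall by a small arc. In the weak case, follow the path of Lemma 5 using Lemma 4(a),(d).

The first four types are distinguished by their small complete lines. For a strong wall, the size tends to zero along them. For a nodal wall, they are relatively compact and not closed. For a dicritical wall they are closed and essential in their leaves, and for a dead wall they are closed and null-homotopic.

Among the other three types, only branched walls have a non-tangential family from $H$ to $H$, by Proposition 9(b). A product wall has a family to the transversal of another wall, and a weak wall has none. So the type is preserved.

Since $\phi_*$ preserves degree, it suffices to identify the terminal ray up to sign.

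* For dead and dicritical walls, it is given by the class of the closed lines.
* For nodal walls, it is the asymptotic direction of a linear flow on a compact invariant torus, which is a topological invariant.
* For product walls, it is given by the class of a family from $H$ to the other transversal.
* For branched walls, apply Lemma 8 to the family $\Theta\gamma_1$.
* For strong walls, the $2k$ discs of Lemma 4(c) parametrize the small complete lines. So $\phi$, followed by a small slide along lines, maps them bijectively and homeomorphically onto the $2k'$ discs of $H'$. This preserves their class up to sign and gives $k=k'$. ∎

By (5), it follows that
$$\chi=1\quad\text{as soon as some $\ell_S$ is positive on some terminal ray.}\tag{6}$$
This holds for any wall that is neither weak nor dead and whose end is not a divergent separatrix.

## 5. Peeling a matching

**Proposition 12.** *Suppose that $W$ and $W'$ are matched and that $H$ is peelable. Then $H'$ is peelable, and the sets obtained by peeling $H$ and $H'$ are matched. The old walls keep their partners, and the new walls correspond to the new walls.*

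*Proof.* By (6), $\chi=1$. We use the notation of §3. Regions that are not being peeled are carried along unchanged, and their walls count as old.

**Step 1: passing to $W^\circ$.** We show that $H'$ is peelable and that $\phi(\Sigma)$ slides homeomorphically onto $\Sigma'$, without changing cyclic orders.

Suppose that $H$ is branched. Then so is $H'$, and Lemma 8 slides $\phi(\Sigma)$ to a covering of $\Sigma'$. This covering has degree one, because $\phi_*\mu_{r+1}=\mu'_{r'+1}$. The family $\gamma$ becomes a tangential family, hence a power $\gamma'^{\,n}$. The map $\phi_*$ preserves the orientation of the lattice and the terminal meridian, so $n=1$. The slide therefore keeps the order of points along each line, and hence keeps cyclic orders.

Suppose that $H$ is strong. Then $\Sigma$ is a positive disc, and $\phi(\Sigma)$ slides onto one of the discs $\Delta'$ of $H'$. Distinct points of $\Sigma$ lie on distinct lines, so cyclic orders are kept. The nontrivial arcs $\gamma_1$ join distinct lines of $\widetilde L$, so $\Delta'$ is positive. By (5), the end $E'$ of $H'$ is not a divergent separatrix.

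If the weak wall of the last box of $H'$ were a boundary wall $K'$, a family would join $\Delta'$ to $\Sigma_{K'}$. Then a family would join $\Sigma$ to $\Sigma_K$, and its last letter would contradict Proposition 9(c). So $E'$ has its block in $W'$. It has a second special point, since otherwise the leaves of this block are discs and $\Theta\gamma_1$ is trivial. Thus $H'$ is peelable, and we identify $\Delta'$ with $\Sigma'$.

In both cases, conjugate $\Theta$ by the slides and identifications. We obtain a homeomorphism $z\mapsto z'$ from $\Sigma$ to $\Sigma'$, and a small continuous isomorphism, still written $\Theta$, between the arcs of $W^\circ$ and $W'^\circ$. It satisfies (M2) and (M3).

**Step 2: recognizing the $\gamma_i$.** This is a version of Nielsen's argument on the circle at infinity. Let $\Pi$ be the set of families from $\Sigma$ to $\Sigma$ whose source map is the identity. By Lemma 6 and Proposition 9(c), it is the group
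$$\Pi=\langle\gamma_1\rangle*\dots*\langle\gamma_s\rangle .$$
By Lemma 7, $\gamma_i$ has the order of $H_i$ if that wall is dead, and infinite order otherwise.

The endpoints in $\widetilde L$ give $\Pi$ a cyclic order, and $\Theta:\Pi\to\Pi'$ is an isomorphism preserving it. The element $\gamma$ is the immediate successor of $1$, so $\Theta\gamma=\gamma'$.

We claim that there are a bijection $i\mapsto i'$ and elements $u_i\in\Pi'$ such that
$$\Theta\gamma_i=u_i\,\gamma'_{i'}\,u_i^{-1}.\tag{7}$$
If $s=1$, both groups are cyclic, so $s'=1$ and (7) is already proved.

Let $s\ge2$. By (3), $\Pi$ is the fundamental group of a hyperbolic orbifold disc. This disc has geodesic boundary $\gamma$, a cone point for each dead $H_i$, and a cusp for each other $H_i$. The cyclic order of $\Pi$ is that of the orbit of a boundary point in the universal cover, since both orders are read from the same pieces glued along gates. Outward normal rays carry this orbit to the circle at infinity.

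For $g\in\Pi$ of infinite order, consider the orientations of the triples $(a,ga,g^2a)$ with $a\in\Pi$. They all agree if $g$ is parabolic. If $g$ is hyperbolic and not conjugate to a power of $\gamma$, the orbit has points on both sides of its axis, and both orientations occur.

Hence $\Theta$ takes primitive parabolic elements to primitive parabolic elements turning in the same direction. It also preserves maximal finite subgroups, which are the conjugates of the finite factors. In each of these, the cyclic order singles out the smallest positive rotation. This proves (7).

**Step 3: recognizing the letters.** Let $z\in\widetilde L$ lie over $\Sigma$. Call the endpoints of small arcs from $z$ to $\Sigma$ or to old transversals *marked points*. Let $V_i(z)$ be the set of marked points reached from $z$ by words that do not begin with colour $i$. These are the marked points on the same side as $z$ of the adjacent gate of colour $i$.

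The gates at $z$ and $z\gamma_i$ are joined by a segment of $\partial\widetilde L$ containing no marked point. So, if $\gamma_i$ has infinite order, the sets $V_i(z\gamma_i^j)$ are disjoint consecutive intervals in the cyclic order.

Fix $i$, and abbreviate $g=\gamma_i$, $g'=\gamma'_{i'}$, $u=u_i$, $V=V_i$ and $V'=V'_{i'}$. Choose $u$ so that it does not end with colour $i'$, and put $z''=z'u$. Then
$$z'\in V'(z''),\qquad (zg^j)''=z''g'^{\,j}.$$

*Claim.* Let $\alpha$ be an arc of $W_i$ from $z\in\Sigma$ to a marked point $e$. If $e$ lies over $\Sigma$, then $u^{-1}\Theta(\alpha)u$ is an arc of $W'_{i'}$. If $e$ lies over an old wall, then $u^{-1}\Theta(\alpha)$ is an arc of $W'_{i'}$.

If $H_i$ is dead, $\alpha$ is a power of $g$ and the claim follows from (7). So let $g$ have infinite order. For any marked point $q$ and any marked $z_1$ over $\Sigma$, compare $q$ with $z_1g^{-1}$ and $z_1g$. By (M2),
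$$\begin{aligned}q'\in V'(z_1'')&\ \Longrightarrow\ q\in V(z_1g^j)\ \text{ for some }|j|\le1,\\ q\in V(z_1)&\ \Longrightarrow\ q'\in V'(z_1''g'^{\,j})\ \text{ for some }|j|\le1.\end{aligned}\tag{8}$$

Suppose that the claim fails. Write $u^{-1}\Theta\alpha=ab$, where $a$ is a possibly trivial arc of $W'_{i'}$ ending on $\Sigma'$, and $b$ does not begin with colour $i'$. Put $\beta=\Theta^{-1}(uau^{-1})$ and $z_1=z\beta$. Then $a$ ends at $z_1''$, and $e'\in V'(z_1'')$. By (8),
$$\alpha=\beta g^jv,$$
where $v$ does not begin with colour $i$. The word $v$ is nonempty, for otherwise $\Theta\alpha=uag'^{\,j}u^{-1}$ and the claim holds.

Since $\alpha$ lies in $W_i$, the word $v\alpha^{-1}$ still begins with a colour other than $i$. So $z\in V(z_1g^j)$. By (8), $z'\in V'(z_1''g'^{\,m})$ for some $|m|\le 2$.

The arc from $z_1''g'^{\,m}$ to $z'$ is $(ag'^{\,m})^{-1}u^{-1}$. It begins with colour $i'$ unless $a=g'^{\,-m}$. Hence $a=g'^{\,-m}$, so $\beta=g^{-m}$ and $\alpha=g^{j-m}v$. This contradicts Lemma 6, because $\alpha$ lies in $W_i$ and $v$ begins with another colour. The claim is proved. The same argument applies to $\Theta^{-1}$.

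Now let $\alpha$ be an arc of the peeled set between two old transversals. Suppose that $\Theta\alpha$ has at least two letters, and let the first be $a$, of colour $i'$. The claim for $\Theta^{-1}$ shows that $\beta=\Theta^{-1}(au_i^{-1})$ lies in $W_i$. So $\beta^{-1}\alpha$ is an arc of $W_i$ starting on $\Sigma$. By the claim, $a^{-1}\Theta\alpha$ lies in $W'_{i'}$, a contradiction. Thus $\Theta\alpha$ is an arc of the peeled set.

**Step 4: the new matching.** On $\Sigma_{H_i}$ use the map $z\mapsto z''$, and conjugate $\Theta$ by the $u_i$ accordingly. Condition (M1) follows from (7) and Step 3. For (M3), prolong the paths $\tau_z$ by the families used to conjugate.

For (M2), note that the cyclic order of boundary points of a leaf of $W_i$ can be computed in $W^\circ$. To do so, replace each point $z$ over $\Sigma_{H_i}$ by any point of $V_i(z)$. Since $z\in V_i(z)$ and $z'\in V'_{i'}(z'')$, this order is preserved. ∎

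## 6. Proof of Theorem 1

Start with the matching of Proposition 10, and apply Proposition 12 until no wall on either side is peelable. The process stops because each step removes a block. Call a wall *recorded* if it is peeled at some step or is a boundary wall at the final stage.

Call the following curves *principal*:

* the members of $\mathcal S$ and the divergent separatrices;
* the dicritical components;
* the invariant components of $D$ that have a weak point or at least three special points.

The other components of $D$ form *strings*. A string either joins two principal curves or is attached to only one. An intersection point of two principal curves counts as an empty string.

### 6.1. The recorded chains cover the reduction

Let $E\subset D$ be an invariant principal component whose block is never removed. Take a path from $E$ as in Lemma 5, starting through a weak point of $E$ if there is one. It leaves the final region through a wall $K$. Reading it backwards shows that $K$ is branched, or is strong with the block of its end in that region. But $K$ is not peelable. So $K$ is strong, its end is $E$, and $E$ has only one special point.

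Now cut a string at its nodes. By Lemma 5, each part has an invariant principal extremity $C_0\subset Z$ for which the adjacent special point is not weak. By the preceding paragraph, either $C_0\in\mathcal S$ or the block of $C_0$ has been removed. So either that block was removed by peeling along this string, or the wall of $C_0$ facing the string is recorded. In the second case the wall is not weak, again by the preceding paragraph.

Every string is therefore either the chain of a recorded non-weak wall, or the union of the chains of two final nodal walls ending at the same node. In particular, all non-principal components have self-intersection at most $-2$.

Suppose that $\chi=-1$. By (6), $D$ has no principal component, hence no $(-1)$-curve, and so $D=\emptyset$. Again by (6), $\mathcal F$ is then a saddle-node with divergent weak branch. The same holds for $\mathcal F'$, and the ranks agree by Proposition 11. So we may assume that $\chi=1$.

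### 6.2. Principal curves and incidence

Pair the members of $\mathcal S$ and $\mathcal S'$ by $h$, and pair the ends of corresponding peeled walls. Matched walls then belong to paired curves.

A final strong wall ends in one of three ways: on a divergent separatrix, on a component whose weak wall is itself a boundary wall, or on a component with one special point. The first case is recognized by the vanishing of all $\ell_S$ on the terminal ray. The second is recognized by the existence of small arcs to another boundary wall. So matched walls end in the same way.

In the first and third cases, we pair their ends. In the second case, and for product walls, $\Theta$ shows that the walls at the far extremities are matched, so the ends are already paired.

It remains to treat nodes and dicritical components. Fix distinct $S_1,S_2\in\mathcal S$, and put $v_i(C)=\operatorname{ord}_Cf_{S_i}$. For each exceptional $C$,
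$$C^2\,v_i(C)+\sum_{\bar C\text{ adjacent to }C}v_i(\bar C)=0.\tag{9}$$
So the numbers $v_1(C)v_2(\bar C)-v_1(\bar C)v_2(C)$ define a flow on the dual tree of $Z$. It is conserved at exceptional vertices, is positive out of $S_1$, and vanishes on the edges to the members of $\mathcal S$ other than $S_1,S_2$. It is therefore positive along the path from $S_1$ to $S_2$ and zero elsewhere.

Thus $\ell_{S_1}$ and $\ell_{S_2}$ are independent on the lattice of a corner exactly when the corner lies on this path. Moreover, $\ell_{S_2}/\ell_{S_1}$ increases strictly through the successive cones $\langle\mu_C,\mu_{\bar C}\rangle$ of the path.

Suppose that two distinct final walls $K_1,K_2$ end at the same node or on the same dicritical component. Lemma 5 provides $S_1,S_2\in\mathcal S$ whose connecting path contains both chains. The forms $\ell_{S_1},\ell_{S_2}$ are independent on both walls, and their ratio is the same on the two terminal rays.

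By (5) and Proposition 11, the same holds for $K_1',K_2'$. By strict monotonicity, these walls also end at the same node or on the same dicritical component. The converse follows by symmetry.

Every dicritical component is the end of the wall of a member of $\mathcal S$. We have therefore paired all principal curves and all strings, compatibly with incidence. At a node, the maps $\phi_*$ of the two walls agree on their common lattice, because both preserve the independent forms $\ell_{S_1},\ell_{S_2}$.

### 6.3. Strings and self-intersections

For each string we now have a lattice isomorphism preserving the meridians of its two extremities. For a dead string, it preserves $\mu_0$ and $\mu_{r+2}$.

The intermediate meridians satisfy (2) with $-C_j^2\ge2$. They are therefore the Hirzebruch–Jung subdivision of the cone spanned by the two extreme classes, which depends only on the cone and the lattice [F, §2.6]. So paired strings have the same length, and $\phi_*\mu_j=\mu_j'$ for every $j$. This gives an isomorphism of dual graphs.

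By (5), $\operatorname{ord}_Cf_S=\operatorname{ord}_{C'}f_{h(S)}$ for all $C$ and $S$. These numbers are positive for exceptional $C$, so (9) shows that self-intersections are preserved.

Each saddle-node ends the chain of a recorded strong wall, so its position, its rank and its weak branch are preserved. The position and the eigenvalue ratio of a node are determined by the terminal ray. The remaining singular points are saddles.

Finally, any two separatrices through a dicritical component can be included in $\mathcal S$. Their images then meet the same dicritical component. So the isomorphism is also compatible with $S\mapsto h(S)$ for the separatrices outside $\mathcal S$. This proves Theorem 1. ∎

### 6.4. Proof of Corollary 2

Parts (b) and (c) are immediate, and so is the case $D=\emptyset$.

Let $m_E$ be the order of $\pi^*\omega$ along $E$. The normal bundle of the reduced foliation is $N=\mathcal O(-\sum m_EE)$. The index formulas [B, Chapter 2] give
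$$N\cdot E=2\quad(E\text{ dicritical}),\qquad N\cdot E=E^2+\sum_pZ_p(E)\quad(E\text{ invariant}).$$
Here $p$ runs over the singular points on $E$. The index $Z_p(E)$ is $k+1$ at a weak point of rank $k$, and $1$ otherwise. The intersection matrix is invertible, so Theorem 1 gives $m_E=m_{E'}$ for all $E$.

An isomorphism of weighted dual graphs commutes with contractions. It therefore preserves the component $E_1$ created by the first blow-up. We have $m_{E_1}=\nu$ if $E_1$ is invariant, and $m_{E_1}=\nu+1$ if it is dicritical. This proves (a).

Let a formal separatrix $S$ meet $E$ at $p$, and let $\kappa_E$ be the order of $\pi^*(dx\wedge dy)$ along $E$. On the normalization of $S$, the field $B\partial_x-A\partial_y$ vanishes to order $m_E-\kappa_E+Z_p(S)$, where $Z_p(S)=0$ if $p$ is regular. So the generic polar curve $\Gamma$ satisfies
$$(\Gamma\cdot S)_0=m_E-\kappa_E+Z_p(S)+\operatorname{mult}_0S-1 .$$
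Every term on the right is preserved. This proves (d). ∎
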